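\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem*{problem}{Problem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\title[Strong property (T) and actions on $L^p$]{Strong property (T) does not imply the fixed point property on $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
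For every $p>2$ we construct a finitely generated group which has Lafforgue's strong property (T) and acts on $\ell^p$ by affine isometries with unbounded orbits. Thus strong property (T) for Hilbert spaces does not imply its Banach space version, even for uniformly convex spaces. The group has strong property (T) with respect to $L^r$-spaces exactly when $\frac{p}{p-1}<r<p$.

The main ingredient is a vector in $\ell^p$ which contains many scaled copies of itself. This makes its small multiples expressible by short words, and a spectral estimate in finite affine planes then controls the corresponding translation in every Hilbert space representation of small exponential growth.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Landscape}

Strong property (T) extends Kazhdan's property (T) from unitary representations to representations whose norms grow at a small exponential rate. Lafforgue \cite{Laf08} introduced it as an obstruction to an approach to the Baum--Connes conjecture. It has since been used to construct superexpanders \cite{Laf08,Laf09} and in the work on Zimmer's conjecture \cite{BFH}; see \cite{dlS22} for a survey.

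Let $\Gamma$ be a finitely generated group with word length $|\cdot|$, and let $\cE$ be a class of complex Banach spaces containing $\CC$. For $s>0$, $C\geq1$ and $f\in\CC\Gamma$ put
\begin{equation}\label{eq:norm}
\|f\|_{s,C}=\sup_\pi\|\pi(f)\|,
\end{equation}
where $\pi$ runs over the representations on spaces in $\cE$ with $\|\pi(g)\|\leq Ce^{s|g|}$ for all $g$. A \emph{Kazhdan projection} is an element $P$ of the completion of $\CC\Gamma$ which acts as $1$ in the trivial representation and satisfies $gP=Pg=P$ for all $g\in\Gamma$. Each $\pi(P)$ is then an equivariant projection onto the invariant vectors. The group has \emph{strong property (T) with respect to $\cE$} if, for some $s>0$, a Kazhdan projection exists for every $C$. Without qualification, the term refers to Hilbert spaces. \emph{Strong Banach property (T)} refers to all classes of nontrivial type.

Higher rank simple groups over local fields and their lattices have strong property (T), by work of Lafforgue, Liao, de Laat and de la Salle \cite{Laf08,Liao,dLdlS,dlS19}. They have it with respect to $L^r$-spaces too, for every $1<r<\infty$ \cite{dlS16,dlS19}; see also \cite{Yao} for the Banach version for $\mathrm{SL}_3(\R)$. The passage from $L^2$ to $L^r$ has a simple explanation. The proofs rest on exponentially small bounds for differences of averaging operators, and such bounds survive interpolation. Likewise, for $\widetilde A_2$-buildings one method yields both strong property (T) for cocompact lattices and the vanishing of first $\ell^r$-cohomology \cite{LSW}.

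Hyperbolic groups fail on both counts. If infinite, they do not have strong property (T) \cite{Laf08}, and they act on $\ell^p$ without fixed points for large $p$ \cite{BP,Yu}. For $\mathrm{Sp}(n,1)$ there is even a proper uniformly Lipschitz affine action on a Hilbert space \cite{Nis}.

These examples do not tell us whether the Hilbert and Banach versions of strong property (T), which are kept apart in the literature (see \cite{dLdlS} and \cite[Section 4.3]{dlS22}), are in fact different properties. Recall that $\Gamma$ has \emph{property $FL^p$} if each of its affine isometric actions on an $L^p$-space has a fixed point. This is a consequence of strong property (T) with respect to $L^p$-spaces.

\begin{problem}
Does strong property (T) imply strong Banach property (T)? Does it at least imply $FL^p$ for all $1<p<\infty$?
\end{problem}

The general implication known to us is the one which already follows from property (T): a Kazhdan group has $FL^p$ for $1<p<2+\eps$, with $\eps>0$ depending on the group \cite{BFGM}. We know of no earlier example of a group with strong property (T) and a fixed point free isometric action on a uniformly convex space.

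\subsection{Results}

We answer both questions in the negative, for every $p>2$. For $\theta\in(0,1]$ we use a class of Banach spaces $\cE_\theta$, defined in Section \ref{subsect:banach}. It contains all Hilbert spaces $H$, all complex interpolation spaces $[E_0,H]_\theta$, and all $L^r$-spaces with $\max(r,r')\leq 2/\theta$. Here $r'=r/(r-1)$.

\begin{thm}\label{thm:main}
For every $p\in(2,\infty)$ there is a finitely generated group $\Gamma_p$ with the following properties.
\begin{enumerate}
\item[(i)] It has strong property (T) with respect to $\cE_\theta$ for every $\theta\in(2/p,1]$. In particular, it has strong property (T).
\item[(ii)] For every $r\in[p,\infty)$, it acts on $\ell^r$ by affine isometries with unbounded orbits.
\end{enumerate}
\end{thm}

The Kazhdan projections in (i) are limits of symmetric, finitely supported probability measures. By the result of \cite{BFGM} quoted above, no single group can serve for all $p>2$.

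The two parts of Theorem \ref{thm:main} meet at the same exponent, so they determine the behaviour of $\Gamma_p$ on the whole scale of $L^r$-spaces.

\begin{thm}\label{thm:range}
Let $p\in(2,\infty)$ and $r\in(1,\infty)$.
\begin{enumerate}
\item[(i)] $\Gamma_p$ has strong property (T) with respect to $L^r$-spaces if and only if $p'<r<p$.
\item[(ii)] $\Gamma_p$ has $FL^r$ if and only if $r<p$.
\item[(iii)] There is $s>0$ such that every affine action of $\Gamma_p$ on a Hilbert space, with Lipschitz constants $O(e^{s|g|})$, has a fixed point.
\end{enumerate}
\end{thm}

By (i), strong property (T) with respect to $L^r$-spaces is a different property for each $r\geq2$. By (ii), the critical exponent of $\Gamma_p$ in the sense of \cite{MdlS} equals $p$. By (iii), an unbounded isometric action on $\ell^p$ cannot in general be traded for an unbounded uniformly Lipschitz affine action on a Hilbert space.

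\begin{rem}
Our actions are not proper, and we make no claim about finite presentability. We do not know whether there are examples with either additional property.
\end{rem}

\subsection{Organisation}

Section \ref{sect:outline} describes the strategy and the origins of the tools, and Section \ref{sect:prelim} fixes notation. Section \ref{sect:measures} gives a criterion for strong property (T) and a way of verifying it. We construct the linear part of $\Gamma_p$ in Section \ref{sect:linear} and the translation part in Section \ref{sect:vector}. Theorems \ref{thm:main} and \ref{thm:range} are proved in Sections \ref{sect:main} and \ref{sect:range}.

\section{Outline of the construction}\label{sect:outline}

The group $\Gamma_p$ is generated by a group $\Lambda$ of coordinate permutations of $\ell^p$ and by the translation $t(b)$ by one vector $b$. For a sequence of integers $q\to\infty$, we look for probability measures on words of length $O(\log q)$ which are invariant up to a negative power of $q$. Such words have norm at most $Cq^{O(s)}$ in the representations under consideration, and this loss is harmless when $s$ is small.

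Suppose that $\Lambda$ has strong property (T), and consider a $\Lambda$-invariant vector $v$ in a Hilbert space representation $\pi$ of $\Gamma_p$. Take disjointly supported copies $b_L$ of $b$, indexed by the lines $L$ of the affine plane $\F_q^2$, with $b_{L_0}=b$. To each point $y$ attach the vector
\[
z_y=\eps\sum_{L\ni y}b_L .
\]
By the spectral gap of the point--line graph, the average of $\pi(t(z_y))v$ over a typical line is within about $q^{-1/2}$ of its average over the plane. If $\Lambda$ realises the symmetries of the plane, the same holds for the line $L_0$. Now change the sign of $b_{L_0}$. This hardly affects the average over the plane, while it translates the average over $L_0$ by $-2\eps b$. So the latter average is invariant under $t(2\eps b)$ up to $q^{-1/2}$, and under $t(b)$ up to $\eps^{-1}q^{-1/2}$. The vectors $z_y$ stay bounded in $\ell^p$ for $\eps$ as large as $q^{-1/p}$. The resulting error $q^{1/p-1/2}$ is small precisely because $p>2$.

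Two things have to be arranged. First, the translations by the $z_y$ and by the multiples of $\eps b$ must be words of length $O(\log q)$. Adding generators for this purpose would be circular, as the new generators would need the same treatment. We instead choose $b$ to contain all the required scaled copies of itself, and cut them out by commutators.

Second, $\Lambda$ must have strong property (T) and contain many prescribed permutations as short words. We use elementary matrices over a ring of operators on an infinite tensor product. A finite field acting on one spare tensor factor gives a measure which is almost invariant under the generators acting on the other factors. Averaging over the position of the spare factor removes its special role.

Several of the tools are borrowed. Small angles between finite subgroups were used to prove property (T) by Dymara and Januszkiewicz \cite{DJ}, and in non-unitary settings by Oppenheim \cite{Opp}. The cyclic family of root subgroups, and the angle estimate of Lemma \ref{lem:heisenberg}, follow Ershov and Jaikin-Zapirain \cite{EJ}. Transferring scalar spectral estimates, in particular point--line estimates, to representations of small growth is Lafforgue's method \cite{Laf08,Laf09}; the interpolation step is as in \cite{Pis,dlS16}. Lemma \ref{lem:encoding} is a quantitative form of a classical device for placing countably many elements in a finitely generated group or ring \cite{NN,OVW,Gal}. We prove all of these in the form that we need.

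\section{Preliminaries}\label{sect:prelim}

\subsection{Banach spaces}\label{subsect:banach}

Finite sets carry the uniform probability measure, and $\E$ denotes the average. Let $\cE_\theta$ be the class of complex Banach spaces $E$ with the following property. Whenever $\Omega,\Omega'$ are finite and $T:\R^\Omega\to\R^{\Omega'}$ is a linear contraction for both the $L^1$- and the $L^\infty$-norms, one has
\begin{equation}\label{eq:class}
\|T\otimes\mathrm{id}_E\|_{L^2(\Omega;E)\to L^2(\Omega';E)}\leq\|T\|_{L^2\to L^2}^{\theta}.
\end{equation}
By the Schur test, the left side is at most $1$ for every Banach space. It equals $\|T\|_{L^2\to L^2}$ for a nonzero Hilbert space. Complex interpolation therefore gives the examples listed in the Introduction. The class $\cE_\theta$ is closed under $\ell^2$-sums of two spaces, and under duality, since the adjoint of $T$ satisfies the same hypotheses as $T$.

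Until Section \ref{sect:range}, the seminorms \eqref{eq:norm} refer to $\cE_\theta$ for a fixed $\theta\in(0,1]$. They are submultiplicative. If $\check f(g)=f(g^{-1})$, then passing to contragredient representations shows that
\begin{equation}\label{eq:check}
\|\check f\|_{s,C}=\|f\|_{s,C}.
\end{equation}

\subsection{Notation}\label{subsect:notation}

We view group elements and finitely supported measures as elements of $\R\Gamma$. The uniform measure on a finite subgroup $H$ is denoted by $[H]$. For $n\geq1$ put
\[
q=q_n=2^{2^n},\qquad\text{so that}\quad q_{n+1}=q_n^2 .
\]
Most objects below are families which depend on $n$ and possibly on further parameters, and we often suppress $n$. \emph{The constants in the following definitions must not depend on $n$ or on these parameters.}

A family of finite sets has \emph{polynomial size} if their cardinalities are at most $q^A$ for some $A$. A family of elements of $\Gamma$ is \emph{short} if their word lengths are at most $A\log q$ for some $A$. A family of measures is short if the elements of their supports are. For $a\geq0$ and families $f,f'$ in $\R\Gamma$, we write
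\[
f\approx_a f'
\]
if there is $A$ such that for all $s>0$ and $C\geq1$ we have
\[
\|f-f'\|_{s,C}\leq K(s,C)\,q^{As-a}
\]
with some finite $K(s,C)$. We call $f$ \emph{tame} if $f\approx_00$.

Short probability measures and their differences are tame. The relation $\approx_a$ is transitive. It is preserved by averaging over a parameter, and by multiplication on either side by a tame family. None of these notions depends on the finite generating set. Shortness and the relations $\approx_a$ in a finitely generated subgroup remain valid in the ambient group, by restriction of representations.

\subsection{Elementary matrices}\label{subsect:EL}

Let $R$ be a unital $\F_2$-algebra. For $i\neq j$, let $e_{ij}(x)$ be the $4\times4$ matrix which differs from the identity by the entry $x$ in position $(i,j)$. These matrices generate the group $\EL_4(R)$, which contains all permutation matrices. For distinct $i,j,l$ we have
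\begin{equation}\label{eq:steinberg}
e_{ij}(x)e_{ij}(y)=e_{ij}(x+y),\qquad [e_{ij}(x),e_{jl}(y)]=e_{il}(xy).
\end{equation}
Hence, if $M\ni1$ generates $R$ as a ring, then the matrices $e_{i,i+1}(x)$ with $x\in M$ and $i\in\Z/4\Z$ generate $\EL_4(R)$. For a unit $x$, Whitehead's identity reads
\begin{equation}\label{eq:whitehead}
\diag(x,x^{-1},1,1)=e_{12}(x)e_{21}(x^{-1})e_{12}(x)\cdot e_{12}(1)e_{21}(1)e_{12}(1).
\end{equation}
In particular, if $x^2=1$, then $\diag(x,x,x,x)$ is a product of twelve elementary matrices with entries $x$ or $1$. We denote this scalar matrix by $x$ as well.

\section{Almost invariant measures}\label{sect:measures}

\begin{defn}
Let $H\leq\Gamma$ be finitely generated groups and let $a>0$. A short sequence $\mu=(\mu_n)$ of probability measures on $\Gamma$ is \emph{$a$-invariant under $H$} if $g\mu\approx_a\mu$ for each fixed $g\in H$.
\end{defn}

It is enough to check this on generators of $H$. Also, if $(\mu_n)$ is $a$-invariant, then the shifted sequence $(\mu_{n+1})$ is $2a$-invariant.

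\begin{lem}\label{lem:words}
Let $\mu$ be $a$-invariant under $H$, and let $0<a'<a$. Then $h\mu\approx_{a'}\mu$ for every family $h$ which is short in $H$.
\end{lem}

\begin{proof}
Write $h=g_1\cdots g_m$ in a finite symmetric generating set of $H$, with $m=O(\log q)$. Then
\[
(h-1)\mu=\sum_{i=1}^m g_1\cdots g_{i-1}(g_i-1)\mu .
\]
Every summand is $\approx_a0$, uniformly, and $m=O(q^{a-a'})$.
\end{proof}

\begin{prop}\label{prop:criterion}
Suppose that for some $a>0$ there is a sequence of measures on $\Gamma$ which is $a$-invariant under $\Gamma$. Then $\Gamma$ has strong property (T) with respect to $\cE_\theta$.
\end{prop}

\begin{proof}
Let $\mu$ be such a sequence and put $m_n=\mu_n\check\mu_n$. These symmetric probability measures again form an $a$-invariant sequence. By Lemma \ref{lem:words} and \eqref{eq:check},
\[
\nu_nm_n\approx_{a/2}m_n\approx_{a/2}m_n\nu_n
\]
for every short sequence of probability measures $\nu_n$. The same holds with $m_{n+1}$ in place of $m_n$. Therefore
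\[
m_n\approx_{a/2}m_{n+1}m_n\approx_{a/2}m_{n+1}.
\]
So there is $A$ such that $m_{n+1}-m_n$, $gm_n-m_n$ and $m_ng-m_n$, for all generators $g$, have seminorm at most $K(s,C)q_n^{As-a/2}$. Fix $s>0$ with $As<a/2$. Then for every $C$ the sequence $(m_n)$ is Cauchy, and its limit is a Kazhdan projection.
\end{proof}

The next lemma is the only place where inequality \eqref{eq:class} is applied.

\begin{lem}\label{lem:transfer}
Let $0<a\leq\theta/2$. Let $T:\R^\Omega\to\R^{\Omega'}$ have norm at most $2$ for the $L^1$- and $L^\infty$-norms, and at most $q^{-1/2}$ for the $L^2$-norm. Let $F:\Omega\to\R\Gamma$ be tame, and let $f\in\R\Gamma$. Suppose that there are short elements $\gamma_y$ with
\[
\gamma_yf\approx_a(TF)(y)\qquad(y\in\Omega').
\]
Then $f\approx_a0$.
\end{lem}

\begin{proof}
Let $\pi$ be as in \eqref{eq:norm} and let $v$ be a unit vector. Apply \eqref{eq:class} to $T/2$ and the function $x\mapsto\pi(F(x))v$. We find $y\in\Omega'$ with
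\[
\|\pi((TF)(y))v\|\leq2q^{-\theta/2}\max_x\|F(x)\|_{s,C}.
\]
Consequently
\[
\|\pi(f)v\|\leq\|\gamma_y^{-1}\|_{s,C}\Big(2q^{-\theta/2}\max_x\|F(x)\|_{s,C}+\|\gamma_yf-(TF)(y)\|_{s,C}\Big).
\]
The hypotheses bound the right side by $K(s,C)q^{As-a}$, uniformly in $y$.
\end{proof}

\begin{lem}\label{lem:signs}
Let $0<a\leq\theta/2$ and $\Omega=\F_2^{2^n}$, a set with $q$ elements. Let $F:\Omega\to\R\Gamma$ be tame. Suppose that there are short elements $\gamma_\xi$ with
\[
\gamma_\xi F(x)\approx_a(-1)^{\langle\xi,x\rangle}F(x)\qquad(\xi,x\in\Omega).
\]
Then $\E_xF(x)\approx_a0$.
\end{lem}

\begin{proof}
Use Lemma \ref{lem:transfer} with $f=\E_xF(x)$ and $(TF)(\xi)=\E_x(-1)^{\langle\xi,x\rangle}F(x)$. The $L^2$-norm of $T$ is $q^{-1/2}$ by Plancherel's identity.
\end{proof}

\section{A rigid group of permutations}\label{sect:linear}

This section provides the linear part of our group.

\begin{thm}\label{thm:linear}
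Let $N$ be a countably infinite set. Let $\mathcal G_n$ be sets of permutations of $N$, and let $\mathcal X_n$ be sets of subsets of $N$, both of polynomial size. Then there are a countable set $Y\supset N$, a finitely generated group $\Lambda$ of permutations of $Y$, and an involution $w\in\Lambda$ with $wN\cap N=\emptyset$, such that:
\begin{enumerate}
\item[(i)] for all $\theta\in(0,1]$ and $a>0$, some sequence of measures on $\Lambda$ is $a$-invariant under $\Lambda$;
\item[(ii)] $\Lambda$ is generated by $w$ and finitely many elements which fix $N$ pointwise;
\item[(iii)] the permutations in $\mathcal G_n$ are restrictions of short elements of $\Lambda$;
\item[(iv)] for $X\in\mathcal X_n$ there are short elements $w_X\in\Lambda$ which agree with $w$ on $X\cup wX$ and fix the rest of $N\cup wN$ pointwise.
\end{enumerate}
\end{thm}

We need two lemmas.

\begin{lem}\label{lem:encoding}
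Let $W$ be an $\F_2$-vector space of countably infinite dimension, and let $\mathcal O_n\subset\End(W)$ have polynomial size. There is a finitely generated unital subring $S\subset\End(W)$ containing all $\mathcal O_n$, such that the matrices $e_{ij}(x)$ with $x\in\mathcal O_n$ are short in $\EL_4(S)$.
\end{lem}

\begin{proof}
Let $\Phi$ be the free group of rank two. Since it has exponential growth, there is a family $(x_h)_{h\in\Phi}$ in $\End(W)$ in which every $x\in\mathcal O_n$ occurs with an index $h$ of length $O(\log q_n)$.

Fix an isomorphism $W\cong\bigoplus_{h\in\Phi}W$. Let $\iota,\varpi\in\End(W)$ be the inclusion of, and the projection to, the summand indexed by the identity. Let $d_h$ permute the summands by left multiplication by $h$, and put $\Delta=\bigoplus_hx_h$. Then
\begin{equation}\label{eq:decode}
x_h=\varpi\,d_{h^{-1}}\,\Delta\,d_h\,\iota .
\end{equation}
Let $S$ be generated by $\iota,\varpi,\Delta$ and the $d_g$, where $g$ runs over the generators of $\Phi$ and their inverses. For such $g$, the matrix $\diag(d_g,1,d_g^{-1},1)$ lies in $\EL_4(S)$ by \eqref{eq:whitehead}, and it conjugates $e_{12}(x)$ to $e_{12}(d_gx)$. So $e_{12}(d_h)$, and hence each $e_{ij}(d_h)$, has length $O(|h|+1)$. By \eqref{eq:steinberg} and \eqref{eq:decode}, four successive commutators give $e_{ij}(x_h)$, still with length $O(|h|+1)$.
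\end{proof}

\begin{lem}\label{lem:heisenberg}
Let $k$ be a unital subfield with $q$ elements of an $\F_2$-algebra, and let $U$ be a finite additive subgroup of the algebra with $kU=Uk=U$. Put $X_1=e_{12}(U)$, $X_2=e_{23}(U)$ and $H=\langle X_1,X_2\rangle$. In every unitary representation of $H$, both $[X_1][X_2]-[H]$ and $[X_2][X_1]-[H]$ have norm at most $q^{-1/2}$.
\end{lem}

\begin{proof}
Let $U'$ be the additive span of the products $xy$ with $x,y\in U$. Then $e_{13}(U')$ is central in the finite group $H=X_1X_2\,e_{13}(U')$. We may assume that it acts through a character $\chi$ of $U'$. If $\chi$ is trivial, then $[X_1][X_2]=[H]$ in the representation.

Otherwise $[H]=0$. By \eqref{eq:steinberg},
\[
[X_2]e_{12}(x)[X_2]=\chi(xy)\,[X_2]e_{12}(x)[X_2]\qquad(x,y\in U).
\]
So this operator vanishes unless $x$ belongs to
\[
U_0=\{x\in U:\chi(xy)=1\text{ for all }y\in U\}.
\]
This is a proper right $k$-subspace of $U$. Hence
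\[
\|[X_1][X_2]\|^2=\|[X_2][X_1][X_2]\|\leq|U_0|/|U|\leq q^{-1}.
\]
The second estimate is the adjoint of the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
\emph{Step 1: the group.} Let
\[
I=\{*\}\sqcup I_1\sqcup I_2\sqcup I_3,\qquad I_j=\{j\}\times\Z .
\]
We call the elements of $I$ \emph{registers}, and single out $i_0=(1,-1)$ and $i_1=(1,-2)$. Fix $o\in N$. Let $V$ be the $\F_2$-vector space whose basis consists of the maps $I\to N$ equal to $o$ at all but finitely many registers. Define $V_{I'}$ in the same way for $I'\subset I$, so that $V=V_{I'}\otimes V_{I\setminus I'}$. An operator of the form $x\otimes1$ is \emph{supported on $I'$}. Operators with disjoint supports commute. A permutation of $I$ acts on $V$, and is supported on the set of registers that it moves.

For each $n$, identify $\Omega=\F_2^{2^n}$ with $\{0,\dots,q-1\}$. Let $\mathcal O_n$ consist of the following operators, all supported on $I_1\cup I_2$:
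\begin{itemize}
\item the elements of a unital copy of $\F_q$ supported on $i_0$, which exists because $V_{\{i_0\}}$ has countably infinite dimension;
\item the transpositions $\sigma_i=(i_0\ i)$, for $i\in\{1,2\}\times\Omega$;
\item for $\xi\in\Omega$, the involution $\gamma_\xi$ of $I$ which exchanges $(1,x)$ and $(2,x)$ for all $x\in\Omega$ with $\langle\xi,x\rangle=1$;
\item the permutations $g^{\pm1}$, for $g\in\mathcal G_n$, acting on the content of the register $i_1$;
\item for $X\in\mathcal X_n$, the idempotent $\eta_X$ which fixes the basis vectors whose register $i_1$ contains an element of $X$, and kills the other basis vectors.
\end{itemize}
Lemma \ref{lem:encoding} gives a finitely generated ring $S$ of operators supported on $I_1\cup I_2$. Let $\omega$ be the involution of $I$ which exchanges $(2,m)$ and $(3,m)$ for all $m\in\Z$, and let $\tau=(*\ i_0)$. Let $R$ be the ring generated by $S$ and $\omega$, and put
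\[
\Lambda'=\EL_4(R),\qquad\Lambda=\langle\Lambda',\tau\rangle,\qquad Y=V^4 .
\]
Here $\tau$ is a scalar matrix. By Section \ref{subsect:EL}, the scalar matrices $\sigma_i$ and $\gamma_\xi$ are short in $\Lambda'$.

\emph{Step 2: properties (ii)--(iv).} Identify $y\in N$ with $(\delta_y,0,0,0)\in Y$, where the basis vector $\delta_y$ has $y$ in the register $i_1$ and $o$ elsewhere. Let $w$ exchange the first two coordinates of $V^4$. The element $\tau$ and the matrices $e_{ij}(x)$ with $j\neq1$ fix $N$ pointwise. Every $e_{i1}(x)$ is conjugate by $w$ to one of these matrices. This proves (ii). For (iii), take $\diag(g,g^{-1},1,1)$, which is short by \eqref{eq:whitehead}. For (iv), take $w_X=e_{12}(\eta_X)e_{21}(\eta_X)e_{12}(\eta_X)$.

\emph{Step 3: invariance under $\Lambda'$.} Let $k$ be the conjugate by $\tau$ of our copy of $\F_q$. It is supported on $*$, so it commutes with $R$. The matrices $e_{ij}(\alpha)$ with $\alpha\in k$ are short in $\Lambda$. Fix a finite generating set $M\ni1$ of $R$, and put
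\[
U=\sum_{x\in M}kx,\qquad U'=\sum_{x,y\in M}kxy,\qquad X_i=e_{i,i+1}(U)\quad(i\in\Z/4\Z).
\]
Since $M$ does not depend on $n$, the relations \eqref{eq:steinberg} show that all matrices $e_{ij}(z)$ with $z\in U'$ lie in $\Lambda$ and are short. So the elements of the finite groups $H_i=\langle X_i,X_{i+1}\rangle$ are short.

Let $f$ be $[X_i][X_{i+1}]-[H_i]$ or $[X_{i+1}][X_i]-[H_i]$. Let $T$ be left convolution by $f$ on $H_i$, and put $F(h)=h^{-1}$. Then
\[
(TF)(h)=\sum_{g\in H_i}f(g)F(g^{-1}h)=h^{-1}f .
\]
Lemmas \ref{lem:heisenberg} and \ref{lem:transfer} give $f\approx_{\theta/2}0$. Moreover, $X_i$ commutes with $X_{i+2}$. Thus the four factors of
\[
\nu=[X_1][X_2][X_3][X_4]
\]
can be put in any order, up to $\approx_{\theta/2}$. Putting $[X_i]$ first shows that $g\nu\approx_{\theta/2}\nu$ for $g\in X_i$. This applies to the generators $e_{i,i+1}(x)$, $x\in M$, of $\Lambda'$. By Lemma \ref{lem:words},
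\begin{equation}\label{eq:nu}
h\nu\approx_{\theta/4}\nu\qquad\text{whenever $h$ is short in $\Lambda'$.}
\end{equation}

\emph{Step 4: invariance under $\Lambda$.} In this step $\approx$ means $\approx_{\theta/4}$. For $i\in\{1,2\}\times\Omega$, the transposition $u_i=(*\ i)=\sigma_i\tau\sigma_i$ is short in $\Lambda$. Define short probability measures
\[
\rho^{(j)}=\E_{x\in\Omega}\,u_{(j,x)}\,\nu\qquad(j=1,2).
\]
Put $F(x)=(u_{(1,x)}-u_{(2,x)})\nu$. From $\gamma_\xi u_i=u_{\gamma_\xi(i)}\gamma_\xi$ and \eqref{eq:nu} we get $\gamma_\xi F(x)\approx(-1)^{\langle\xi,x\rangle}F(x)$. Lemma \ref{lem:signs} gives
\begin{equation}\label{eq:rho12}
\rho^{(1)}\approx\rho^{(2)}.
\end{equation}
The group $\Lambda$ is generated by $\tau$, $e_{12}(\omega)$ and $\EL_4(S)$. We treat these in turn.

Since $\tau u_i=u_i\sigma_i$, relation \eqref{eq:nu} gives $\tau\rho^{(1)}\approx\rho^{(1)}$.

The elements $e_{12}(\omega)$ and $\omega$ of $\Lambda'$ commute with every $u_{(1,x)}$. Hence $e_{12}(\omega)\rho^{(1)}\approx\rho^{(1)}$ and $\omega\rho^{(1)}\approx\rho^{(1)}$. With \eqref{eq:rho12}, the latter gives $\omega\rho^{(2)}\approx\rho^{(1)}$.

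Finally, fix $g\in\EL_4(S)$. The entries of $\omega g\omega\in\Lambda'$ are supported on $I_1\cup I_3$, so this matrix commutes with every $u_{(2,x)}$. Therefore
\[
g\rho^{(1)}\approx g\omega\rho^{(2)}=\omega\,(\omega g\omega)\,\rho^{(2)}\approx\omega\rho^{(2)}\approx\rho^{(1)}.
\]
So $\rho^{(1)}$ is $\theta/4$-invariant under $\Lambda$. Shifting the index a fixed number of times proves (i).
\end{proof}

\section{A self-similar vector}\label{sect:vector}

Fix $p>2$. Put $k_0=0$ and
\[
k_n=\left\lceil\frac{2^n+n}{p}\right\rceil\quad(n\geq1),\qquad\eps_n=2^{-k_n}.
\]
Then for $n\geq1$ the number $1/(2\eps_n)$ is an integer, and
\begin{equation}\label{eq:eps}
(q_n+1)\eps_n^p\leq2^{1-n},\qquad\eps_n^{-1}\leq2\,(q_n\log_2q_n)^{1/p}.
\end{equation}
Let $D_n=\eps_n\Z\cap(0,\eps_{n-1})$. Cutting a binary expansion into blocks shows that
\begin{equation}\label{eq:digits}
\text{every $c\in\eps_n\Z\cap[0,1)$ is a sum $c_1+\dots+c_n$ with $c_m\in D_m\cup\{0\}$.}
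\end{equation}
For $n\geq2$ we have $k_n\leq2k_{n-1}$, and hence
\begin{equation}\label{eq:digitmass}
\sum_{c\in D_n}c^p\leq2^{k_n-k_{n-1}}\,2^{-pk_{n-1}}\leq2^{-(p-1)k_{n-1}}.
\end{equation}

Call a pair $(c,m)$ a \emph{pattern} if it equals $(\eps_n,q_n+1)$ for some $n\geq1$, or if $m=1$ and $c\in D_n$ for some $n\geq1$. By \eqref{eq:eps} and \eqref{eq:digitmass}, the sum of $mc^p$ over all patterns is finite. Choose an integer $B\geq1$ such that $(2B)^p$ exceeds this sum.

Form an alphabet $J$ by taking, for each pattern $(c,m)$, a new set of $m$ letters $j$ of weight $\beta(j)=c/(2B)$. Thus $\sum_{j\in J}\beta(j)^p<1$. Extend $\beta$ multiplicatively to the set $J^*$ of finite words, giving the empty word weight $1$. Then
\begin{equation}\label{eq:summable}
\sum_{v\in J^*}\beta(v)^p=\sum_{l\geq0}\Big(\sum_{j\in J}\beta(j)^p\Big)^l<\infty .
\end{equation}

Let $\N=\{0,1,\dots\}$ and
\[
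N=\N\times J^*\times\{\pm1\}.
\]
We refer to $\{i\}\times J^*\times\{\pm1\}$ as the \emph{slot} $i$. Let $b_i\in\ell^p(N)$ be the function supported on this slot with
\[
b_i(i,v,\pm1)=\pm\beta(v),
\]
and put $b=b_0$. Permutations act on functions by $(gf)(y)=f(g^{-1}y)$.

\begin{lem}\label{lem:extract}
Let $(c,m)$ be a pattern, and let $Z\subset\N$ have at most $m$ elements. There are permutations $\psi,\kappa$ of $N$ such that
\[
c\sum_{i\in Z}b_i=B\cdot\kappa(b-\psi b).
\]
\end{lem}

\begin{proof}
Choose distinct letters $j_i$, $i\in Z$, belonging to the pattern. Let $N'$ be the set of points $(0,j_iv,\pm1)$ with $i\in Z$ and $v\in J^*$. Let $\psi$ change the last coordinate on $N'$ and fix all other points. Then $b-\psi b$ is supported on $N'$, and its value at $(0,j_iv,\pm1)$ is $\pm\frac cB\beta(v)$. The map
\[
(0,j_iv,\pm1)\longmapsto(i,v,\pm1)
\]
is a bijection between two subsets of $N$ with infinite complements. Let $\kappa$ be any permutation of $N$ which extends it.
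\end{proof}

\section{Translations: Proof of Theorem \ref{thm:main}}\label{sect:main}

\subsection{The group}

For each $n$, let $\Pi=\F_q^2$ be the affine plane, and write $\eps=\eps_n$. Identify the $q^2+q$ lines of $\Pi$ with distinct slots, in such a way that one line $L_0$ is the slot $0$. Put
\[
z_y=\eps\sum_{L\ni y}b_L\quad(y\in\Pi),\qquad z_y'=z_y-\eps b\quad(y\in L_0).
\]
For $y\in L_0$, the support $N_y$ of $z'_y$ consists of the slots of the $q$ lines through $y$ other than $L_0$. These supports are pairwise disjoint. Identify $L_0$ with $\F_2^{2^n}$, and let $\mathcal X_n$ consist of the sets
\[
X_\xi=\bigcup_{\langle\xi,y\rangle=1}N_y\qquad(\xi\in\F_2^{2^n}).
\]
Let $\mathcal G_n$ consist of the following permutations of $N$:
\begin{itemize}
\item the map $\varphi$ which changes the last coordinate on the slot $0$ and fixes all other points;
\item for each line $L$, the permutation $\alpha_L$ of the slots induced by a chosen affine transformation of $\Pi$ taking $L_0$ to $L$, where slots not indexed by lines stay fixed;
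\item a pair $\psi,\kappa$ given by Lemma \ref{lem:extract} for each of the vectors $z_y$, $z'_y$, and $cb$ with $c\in D_n$.
\end{itemize}
Both families have polynomial size. Let $\Lambda$, $Y$ and $w$ be given by Theorem \ref{thm:linear}. We keep the same names for the short elements of $\Lambda$ which extend the permutations in $\mathcal G_n$, and we extend functions on $N$ by zero to $Y$. Writing $t(z)$ for the translation by $z$, define
\[
\Gamma_p=\langle\Lambda,t(b)\rangle\leq\ell^p(Y)\rtimes\Lambda .
\]
This group is finitely generated. For $r\geq p$ we have $\ell^p(Y)\subset\ell^r(Y)$, so it acts on $\ell^r(Y)$ by affine isometries. The orbit of $0$ contains $\Z b$. This proves part (ii) of Theorem \ref{thm:main}.

\begin{lem}\label{lem:short}
The translations $t(z_y)$, $t(z_y')$, and $t(cb)$ for $c\in\eps_n\Z\cap[0,1)$ belong to $\Gamma_p$ and are short.
\end{lem}

\begin{proof}
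If $z=B\cdot\kappa(b-\psi b)$, then
\[
t(z)=\kappa\,\big(t(b)\,\psi\,t(b)^{-1}\psi^{-1}\big)^B\,\kappa^{-1}.
\]
As $B$ is fixed, this has length $O(\log q_n)=O(2^n)$ when $\psi,\kappa\in\mathcal G_n$. This covers $z_y$, $z'_y$, and $cb$ for $c\in D_n$. For general $c$, the decomposition \eqref{eq:digits} gives length $O(2+4+\dots+2^n)=O(2^n)$.
\end{proof}

\subsection{The invariant sequence}

Fix $\theta\in(2/p,1]$. For the rest of this section, $\approx$ means $\approx_{\theta/2}$. Let $\rho$ be a sequence of measures on $\Lambda$ which is $1$-invariant under $\Lambda$. By Lemma \ref{lem:words}, if $\lambda$ is short in $\Lambda$ and $t(z)$ is short in $\Gamma_p$, then
\begin{equation}\label{eq:equivariant}
\lambda\,t(z)\rho=t(\lambda z)\,\lambda\rho\approx t(\lambda z)\rho .
\end{equation}
Consider the short probability measures
\[
\mu=\E_{y\in L_0}\,t(z_y')\rho .
\]

\begin{lem}\label{lem:Lambda}
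The sequence $\mu$ is $\theta/2$-invariant under $\Lambda$.
\end{lem}

\begin{proof}
A generator which fixes $N$ pointwise fixes every $z'_y$, so \eqref{eq:equivariant} applies directly. By Theorem \ref{thm:linear}(ii), it remains to treat $w$. Put
\[
F(y)=\big(t(z'_y)-t(wz'_y)\big)\rho\qquad(y\in L_0).
\]
The short element $w_{X_\xi}$ exchanges $z'_y$ and $wz'_y$ if $\langle\xi,y\rangle=1$, and fixes both otherwise. So $w_{X_\xi}F(y)\approx(-1)^{\langle\xi,y\rangle}F(y)$ by \eqref{eq:equivariant}. Lemma \ref{lem:signs} now gives
\[
\mu\approx\E_{y\in L_0}\,t(wz'_y)\rho\approx w\mu .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:step}
We have $t(2\eps b)\mu\approx\mu$.
\end{lem}

\begin{proof}
For a function $F$ on $\Pi$ and a line $L$, write $F_L=\E_{y\in L}F(y)$ and $F_\Pi=\E_{y\in\Pi}F(y)$. Define $(TF)(L)=F_L-F_\Pi$. This operator has norm at most $2$ for the $L^1$- and $L^\infty$-norms. Averaging along the lines of one direction is the orthogonal projection onto the span of the characters of $\Pi$ which are trivial in that direction. There are $q+1$ directions, each with $q-1$ such nontrivial characters, and these sets partition the $q^2-1$ nontrivial characters. Hence the $L^2$-norm of $T$ is $(q+1)^{-1/2}$.

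Now take $F(y)=t(z_y)\rho$. The element $\alpha_L$ permutes the vectors $z_y$ according to an affine transformation taking $L_0$ to $L$. By \eqref{eq:equivariant},
\[
\alpha_L(F_{L_0}-F_\Pi)\approx(TF)(L).
\]
Lemma \ref{lem:transfer} gives $F_{L_0}\approx F_\Pi$.

The sign change $\varphi$ fixes $z_y$ unless $y\in L_0$, and $L_0$ makes up a proportion $1/q$ of $\Pi$. So $\varphi F_\Pi\approx F_\Pi$, and therefore $\varphi F_{L_0}\approx F_{L_0}$. On the other hand, $\varphi b=-b$ and $\varphi z'_y=z'_y$. Using \eqref{eq:equivariant} once more,
\[
t(\eps b)\mu=F_{L_0}\approx\varphi F_{L_0}\approx t(-\eps b)\mu .
\]
Multiply on the left by the short element $t(\eps b)$.
\end{proof}

We can now finish the proof. We have
\[
\big(t(b)-1\big)\mu=\sum_{j=0}^{1/(2\eps)-1}t(2j\eps b)\,\big(t(2\eps b)-1\big)\mu .
\]
By Lemmas \ref{lem:short} and \ref{lem:step}, every summand is $\approx0$, uniformly in $j$. With \eqref{eq:eps}, we obtain a constant $A$ such that
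\[
\big\|\big(t(b)-1\big)\mu\big\|_{s,C}\leq K(s,C)\,(\log_2q)^{1/p}\;q^{As+\frac1p-\frac\theta2}
\]
for all $s$ and $C$. Choose $0<a<\frac\theta2-\frac1p$. Then $t(b)\mu\approx_a\mu$. Together with Lemma \ref{lem:Lambda}, this shows that $\mu$ is $a$-invariant under $\Gamma_p$. Proposition \ref{prop:criterion} gives part (i) of Theorem \ref{thm:main}.\qed

\section{The range of exponents: Proof of Theorem \ref{thm:range}}\label{sect:range}

We first recall Lafforgue's passage from Kazhdan projections to fixed points \cite{Laf08,Laf09}. Let $g\cdot v=\pi_0(g)v+c(g)$ be an affine action on a Banach space $E$, with $\|\pi_0(g)\|=O(e^{s|g|})$. The cocycle identity gives $\|c(g)\|=O(|g|e^{s|g|})$. So the linear representation
\[
\pi(g)(v,\zeta)=\big(\pi_0(g)v+\zeta c(g),\,\zeta\big)
\]
on $E\oplus\CC$ satisfies $\|\pi(g)\|=O(e^{2s|g|})$. Suppose that Kazhdan projections exist at the rate $2s$ for a class containing $E\oplus\CC$. Then $\pi(P)(0,1)$ is an invariant vector of the form $(v,1)$, and $v$ is a fixed point. Actions on real spaces are handled by complexifying and taking the real part of a fixed point.

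Applied to Hilbert spaces, this proves (iii).

For (i), suppose first that $p'<r<p$. Then all $L^r$-spaces lie in $\cE_\theta$ with $\theta=2/\max(r,r')>2/p$, and Theorem \ref{thm:main}(i) applies. If $r\geq p$, the action of Theorem \ref{thm:main}(ii) has no fixed point. Since $\ell^r\oplus_r\CC$ is an $L^r$-space, the argument above rules out strong property (T) with respect to $L^r$-spaces. Finally, $f\mapsto\check f$ induces an isometry between the completions for $L^r$-spaces and for $L^{r'}$-spaces, and it preserves Kazhdan projections. This settles the case $r\leq p'$.

For (ii), property $FL^r$ fails for $r\geq p$ by Theorem \ref{thm:main}(ii). It holds for $2\leq r<p$ by (i) and the argument above. In particular $\Gamma_p$ has property (T), which implies $FL^r$ for $1<r<2$ by \cite{BFGM}.\qed

\end{document}
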